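\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Remark}{Remark}[section]
\newtheorem{Definition}{Definition}[section]
\newtheorem{Corollary}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\dvr}{\operatorname{div}}
\newcommand{\J}{\mathcal J}
\newcommand{\E}{\mathcal E}

\begin{document}
\title{Finite time jamming for the compressible Navier--Stokes equations with the hard sphere pressure law}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a hard--sphere pressure does not keep a viscous fluid away from its maximal density. For the three--dimensional barotropic Navier--Stokes system with constant viscosities, no external force and the Carnahan--Starling equation of state, we construct smooth solutions whose density reaches the packing value at one point in finite time. The pressure and the velocity become infinite there. Initial data with this behavior are dense with respect to the relative energy. Up to the singular time the density stays between two positive constants, the velocity stays in a Serrin class and its gradient is in $L^1_tL^\infty_x$. The singularity is a self--similar collapse of nonlinear sound waves at vanishing Mach number. The proof uses no computer assistance.
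\end{abstract}

\section{Introduction}
Let $\Omega$ be the space $\R^3$ or the torus $\R^3/(2\pi\mathbf Z)^3$. We study the system
\begin{equation}\label{NS}
\begin{aligned}
\partial_t\rho+\dvr(\rho u)&=0&&\text{in }(0,T)\times\Omega,\\
\partial_t(\rho u)+\dvr(\rho u\otimes u)+\nabla p(\rho)&=\dvr\mathbb S(\nabla u)&&\text{in }(0,T)\times\Omega,\\
(\rho,u)(0,\cdot)&=(\rho_0,u_0)&&\text{in }\Omega
\end{aligned}
\end{equation}
for the density $\rho$ and the velocity $u$. The viscous stress is
\[
\mathbb S(\nabla u)=\mu\Big(\nabla u+(\nabla u)^\top-\frac23\dvr u\,\mathbb I\Big)+\eta\dvr u\,\mathbb I
\]
with constants $\mu>0$ and $\eta\ge0$. The packing density is normalized to $1$. We assume that
\begin{equation}\label{Press}
\begin{gathered}
p\in C^\infty((0,1)),\qquad p'>0,\\
(1-\rho)^3p(\rho)\text{ extends smoothly to }\rho=1\text{ with a positive value},
\end{gathered}
\end{equation}
and we denote the pressure potential by $P(\rho)=\rho\int_{1/2}^\rho p(r)r^{-2}\,dr$. The main example is the Carnahan--Starling law \cite{CS}
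\begin{equation}\label{CSlaw}
p(\rho)=\theta\rho\,\frac{1+\rho+\rho^2-\rho^3}{(1-\rho)^3},\qquad\theta>0.
\end{equation}
The Percus--Yevick compressibility law, with numerator $1+\rho+\rho^2$, is covered as well.

Global weak solutions for pressures with a pole of order $\beta$ were obtained by Feireisl and Zhang \cite{FZ}, and for $\beta>\frac52$ by Feireisl, Lu and M\'alek \cite{FLM}. Feireisl, Lu and Novotn\'y \cite{FLN} proved weak--strong uniqueness on the torus. Kalousek and Ne\v casov\'a \cite{KN} derived the relative entropy inequality for no--slip boundaries and applied it to the inviscid incompressible limit on expanding domains. We refer to \cite{PZ} for the congestion limit, to \cite{CO} for homogenization and to \cite{GP} for steady heat--conducting flows. For weak solutions one knows that $\rho<1$ almost everywhere. The relative entropy method, on the other hand, needs a comparison density with $\sup\rho<1$. This raises the basic question about the model: can a smooth flow reach the packing density? We call such an event \emph{jamming}.

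For a power law pressure, Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS1,MRRS2} constructed smooth viscous flows that implode. Their result was extended by Buckmaster, Cao-Labora and G\'omez-Serrano \cite{BCG}, by Cao-Labora, G\'omez-Serrano, Shi and Staffilani \cite{CGSS} and by Shao, Wei, Wang and Zhang \cite{SWWZ}. In all these solutions the density tends to infinity, which a hard--sphere law forbids. Moreover, for a power law a smooth flow can be continued if $\nabla u\in L^1_tL^\infty_x$ \cite{HLX1}, or if the density is bounded and the velocity belongs to a Serrin class \cite{HLX2}. Under a restriction on the viscosities a bound on the density alone is sufficient \cite{SWZ}. One might therefore hope that the hard--sphere law prevents singularities.

The aim of this paper is to show that it does not. We construct jamming solutions of \eqref{NS}, and they satisfy all the bounds in the criteria just mentioned. To our knowledge, no singularity arising from smooth data was previously known for \eqref{NS} with a hard--sphere pressure.

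The mechanism is the following. Near the packing density the sound speed is much larger than the velocity. Convection becomes negligible, and the gap $1-\rho$ formally solves the nonlinear wave equation
\[
\partial_t^2(1-\rho)+p_0\Delta(1-\rho)^{-3}=0,\qquad p_0>0.
\]
We find smooth self--similar solutions of this equation that collapse on the length scale $(T-t)^b$, with $b$ close to $1/\sqrt5$. Since $b<\frac12$, viscosity is too slow to stop the collapse.

The general strategy is borrowed from the theory of implosion. The passage through a nearly degenerate sonic point comes from \cite{MRRS1}. The shooting between two consecutive resonances and the use of Taylor polynomials as barriers come from \cite{BCG}. The combination of repulsivity, high order estimates and Brouwer's theorem comes from \cite{MRRS2}, and its non--radial form from \cite{CGSS}. The limit system and its profiles are different here, since they do not solve the Euler equations. The sign information that the shooting requires is obtained by an elementary induction.

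The paper is organized as follows. Section \ref{Prel} contains the main result and the construction of the profile. In Section \ref{Sing} we build the singular solution of \eqref{NS}. The Appendix contains the estimates of the Taylor coefficients and the standard results that we quote.

\section{Definition of classical solutions and preliminaries}\label{Prel}
\begin{Definition}
Fix $\varrho\in(0,1)$. Data $(\rho_0,u_0)$ are \emph{admissible} if $(\rho_0-\varrho,u_0)\in C_c^\infty(\Omega)$ and $0<\rho_0<1$. A \emph{classical solution} on $[0,T)$ is a solution of \eqref{NS} with $0<\rho<1$ and $(\rho-\varrho,u)\in C^1([0,T);H^j(\Omega))$ for all $j$.
\end{Definition}

We write $\gamma_*=\frac{\sqrt5-1}{2}$, so that $\gamma_*(1+\gamma_*)=1$.

\begin{Theorem}\label{Main}
There are exponents $\gamma\in(\frac12,\gamma_*)$, arbitrarily close to $\gamma_*$, with the following property. Put $b=(1+2\gamma)^{-1}$. Let $p$ satisfy \eqref{Press}, let $\mu>0$ and $\eta\ge0$, let $(\rho^*,u^*)$ be admissible and let $r_0\in(0,1]$.

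Then for every sufficiently small $T>0$ there are admissible data $(\rho_0,u_0)$, equal to $(\rho^*,u^*)$ outside $B(0,2r_0)$, whose classical solution exists on $[0,T)$ and satisfies
\begin{equation}\label{Rates}
C^{-1}\ell_0^\gamma\le1-\rho\le C\ell_0^\gamma,\qquad \rho\ge\tfrac12\inf\rho^*,\qquad |u|+\ell_0|\nabla u|\le C\ell_0^{-\gamma},
\end{equation}
where $\ell_0=(T-t)^b+\min\{|x|,r_0\}$. The pair $(\rho-\varrho,u)$ stays bounded in $H^2(\Omega\setminus B(0,r_0))$. There are constants $k_1,k_2>0$ such that, uniformly for $|y|\le1$,
\begin{equation}\label{Limit}
\lim_{t\to T}(T-t)^{b\gamma}\Big(\frac1{1-\rho},u\Big)\big(t,(T-t)^by\big)=(k_1\Sigma,k_2U)(y),
\end{equation}
where $(\Sigma,U)$ is the profile from Theorem \ref{Profile}. Finally,
\begin{equation}\label{SmallEn}
\int_\Omega\tfrac12\rho_0|u_0-u^*|^2+P(\rho_0)-P(\rho^*)-P'(\rho^*)(\rho_0-\rho^*)\le C_*r_0^{3-2\gamma}
\end{equation}
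with $C_*$ independent of $r_0$ and $T$.
\end{Theorem}

Since $4\gamma<3$, $b(1+\gamma)<1$ and $\dvr U(0)\ne0$, we obtain the following consequences.

\begin{Corollary}
The solutions from Theorem \ref{Main} satisfy $\rho(t,0)\to1$, and
\[
p(\rho(t,0))\approx(T-t)^{-3b\gamma},\qquad\|u(t)\|_{L^\infty}\approx(T-t)^{-b\gamma}
\]
as $t\to T$. Nevertheless $u\in L^\infty(0,T;L^4(\Omega))$ and $\nabla u\in L^1(0,T;L^\infty(\Omega))$, and the local Mach number $|u|/\sqrt{p'(\rho)}$ is at most $C\ell_0^\gamma$. Every admissible datum, including the state of rest, is a limit in relative energy of admissible data that jam in arbitrarily short time.
\end{Corollary}

\begin{Remark}
Every positive multiple of $p$ satisfies \eqref{Press}. Thus the theorem applies at all fixed Mach and Reynolds numbers. For the law \eqref{CSlaw} on the torus, the weak--strong uniqueness of \cite{FLN} shows that finite energy weak solutions with the same data jam as well. The data are obtained by tuning finitely many parameters, and we do not claim that jamming is generic. Domains with a boundary and poles of other orders are not treated.
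\end{Remark}

We first put \eqref{NS} in symmetric form. Let $\underline\rho=\frac12\inf\rho^*$ and
\[
\sigma=\int_{\underline\rho}^\rho\frac{\sqrt{p'(r)}}r\,dr,\qquad a(\sigma)=\sqrt{p'(\rho)},\qquad Z=(\sigma,u).
\]
The map $\rho\mapsto\sigma$ is a diffeomorphism of $[\underline\rho,1)$ onto $[0,\infty)$. For $F=(F_0,\mathbf F)$ with values in $\R\times\R^3$ put $\J F=(\dvr\mathbf F,\nabla F_0)$. Then \eqref{NS} becomes
\begin{equation}\label{Sym}
\partial_tZ+u\cdot\nabla Z+a(\sigma)\J Z=\big(0,\rho^{-1}\dvr\mathbb S(\nabla u)\big).
\end{equation}

\begin{Lemma}\label{Sound}
There is $K>0$ such that $(1-\rho)\sigma\to K^{-1}$ as $\sigma\to\infty$ and $a(\sigma)=K\sigma^2+a_1(\sigma)$, where for $\sigma\ge0$ and $i\ge0$
\[
|a_1^{(i)}(\sigma)|\le C_i(1+\sigma)^{\frac32-i},\qquad|\partial_\sigma^i\rho^{-1}|\le C_i(1+\sigma)^{-i}.
\]
\end{Lemma}
\begin{proof}
Let $\vartheta=1-\rho$. By \eqref{Press}, $a=\vartheta^{-2}\psi(\vartheta)$ with $\psi$ smooth and positive on $[0,1-\underline\rho]$. Moreover $d\vartheta/d\sigma=-\vartheta^2(1-\vartheta)/\psi$. Hence $\vartheta\sigma\to\psi(0)=:K^{-1}$, and each derivative in $\sigma$ produces one more factor $\vartheta$. This gives the bounds on $\rho^{-1}$. It also shows that $a''$ is a smooth function of $\vartheta$, equal to $2K$ at $\vartheta=0$. Thus $a_1^{(i)}=O(\vartheta^{i-1})$ for $i\ge2$, and two integrations give the remaining bounds.
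\end{proof}

The leading part of \eqref{Sym} for large $\sigma$ is $\partial_tZ+K\sigma^2\J Z=0$. Its self--similar solutions are described by the next theorem.

\begin{Theorem}\label{Profile}
For a sequence of exponents $\gamma$ increasing to $\gamma_*$, the system
\begin{equation}\label{ProfEq}
(\gamma+y\cdot\nabla)W+\Sigma^2\J W=0\quad\text{in }\R^3,\qquad W=(\Sigma,U),
\end{equation}
has a smooth radially symmetric solution such that
\begin{equation}\label{ProfEst}
\Sigma\ge c\langle y\rangle^{-\gamma},\qquad|\nabla^jW|\le C_j\langle y\rangle^{-\gamma-j}\quad(j\ge0),\qquad\sup_{\R^3}|\nabla(\Sigma^2)|<1.
\end{equation}
\end{Theorem}

\begin{proof}
\emph{Step 1: reduction to a scalar equation.}
Let $r=|y|$ and let a dot denote $r\partial_r$. Put
\[
z=r^2/\Sigma^4,\qquad g=2\dot\Sigma/\Sigma,\qquad U=y\,\Phi/\Sigma.
\]
Then $\dot z=2z(1-g)$, and the two equations in \eqref{ProfEq} read
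\[
\dot\Phi+\Big(3-\frac g2\Big)\Phi+\gamma+\frac g2=0,\qquad\dot\Phi+\Big(1+\gamma-\frac g2\Big)\Phi+\frac g{2z}=0.
\]
Their difference is
\begin{equation}\label{Phi}
(2-\gamma)\Phi=-\gamma-\frac{z-1}{2z}\,g.
\end{equation}
Insert \eqref{Phi} in the first equation and regard $g$ as a function of $z$. The result is
\begin{equation}\label{ODE}
(z-1)(1-g)g'=g^2-g_0^2-\frac{z-1}zG(g),
\end{equation}
where $G(g)=\frac12g+\frac34g^2$ and $g_0=\sqrt{\gamma(1+\gamma)}<1$. We shall find an analytic solution on $[0,\infty)$ with
\begin{equation}\label{Goal}
g(0)=0,\qquad\sup g<1,\qquad|g|<\sqrt z\ \text{ for }z>0,\qquad\lim_{z\to\infty}g=-2\gamma.
\end{equation}

Let us check that this is enough. The solution of $\dot z=2z(1-g(z))$ with $z/r^2\to1$ at the origin is analytic in $r^2$ and increases to infinity. Define $\Sigma=(r^2/z)^{1/4}$ and define $\Phi$ by \eqref{Phi}. Both are smooth functions of $r^2$, so we obtain a smooth solution of \eqref{ProfEq}. The quantity $|\nabla(\Sigma^2)|=|g|/\sqrt z$ is less than $1$, and it tends to zero as $z\to0$ and as $z\to\infty$. Its supremum is therefore less than $1$.

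Since $g\to-2\gamma$ and $2\gamma>1$, we have $\Sigma^2/r\le r^{-2}$ for large $r$. The vector $X=r^\gamma(\Sigma,U\cdot y/r)$ satisfies
\[
\dot X_1=-\frac{\Sigma^2}r\big(\dot X_2+(2-\gamma)X_2\big),\qquad\dot X_2=-\frac{\Sigma^2}r\big(\dot X_1-\gamma X_1\big).
\]
Hence $|\dot X|\le Cr^{-2}|X|$ for large $r$, and $X$ is bounded. As $\Sigma^2/r=r^{-1-2\gamma}X_1^2$, we also get $|\dot X_1|\le Cr^{-2}X_1$, so $X_1$ has a positive limit. Solving the system for $\dot X$ and differentiating shows that all $(r\partial_r)^jX$ are bounded. This proves \eqref{ProfEst}.

\emph{Step 2: the region $0<z<1$.}
At $z=0$ equation \eqref{ODE} has the form treated in Lemma \ref{BB}, with exponent $-\frac12$. It has a unique analytic solution $g_O=\frac23g_0^2z+O(z^2)$. For $0<z<1$ we have $g'>0$ on the line $g=0$ and $g'<0$ on the line $g=g_0$. On the curve $g=\sqrt z$,
\[
(1-z)(1-g)g'<(1-z)\Big(1-\frac1{2\sqrt z}-\frac34\Big)<0.
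\]
Thus $g_O$ exists on $[0,1)$, depends continuously on $\gamma$, and satisfies $0<g_O<\min\{g_0,\sqrt z\}$ for $0<z<1$.

\emph{Step 3: the sonic point $z=1$.}
Put
\[
\xi=1-z,\qquad w=g_0-g,\qquad\epsilon=1-g_0,\qquad\kappa=\frac{2g_0}\epsilon.
\]
We use $\kappa$ as the parameter. It increases to infinity as $\gamma\to\gamma_*$. Equation \eqref{ODE} becomes
\begin{equation}\label{ODEw}
(\epsilon+w)\,\xi w'=w(2g_0-w)-\frac\xi{1-\xi}G(g_0-w).
\end{equation}
We write it as $\xi w'=\mathcal F(\xi,w)$, where $\mathcal F(0,0)=0$ and $\partial_w\mathcal F(0,0)=\kappa$. If $\kappa$ is not an integer, Lemma \ref{BB} gives an analytic solution $w_A=\sum_{j\ge1}c_j\xi^j$. With $G_0=G(g_0)$, $G_1=G'(g_0)$ and $q_j=\sum_{i=1}^{j-1}c_ic_{j-i}$, its coefficients are determined by
\begin{equation}\label{Rec}
\epsilon(\kappa-j)c_j=e_j,\qquad e_j=\Big(1+\frac j2\Big)q_j+G_0+\sum_{i<j}\Big(\frac34q_i-G_1c_i\Big).
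\end{equation}
The number $e_j$ involves only $c_1,\dots,c_{j-1}$. By Lemma \ref{Coef}, it is positive if $\kappa$ is large and $j<\kappa+1$.

Fix a large even integer $n$. We claim that $w_O=g_0-g_O$ coincides with $w_A$ for some $\kappa\in(n,n+1)$.

Since $\mathcal F(0,w)>0$ for $0<w\le g_0$, we have $w_O\to0$ as $\xi\to0_+$. Near the origin $\mathcal F\ge\frac32w-C\xi$ for $w\ge0$ and $\xi\ge0$, so $w_O/\xi$ is increasing wherever it exceeds $2C$. Hence $w_O=O(\xi)$. These bounds are locally uniform in $\kappa$.

Let $j\in\{n,n+1\}$ and $0<|\kappa-j|\le\frac12$. The difference $D=w_O-\sum_{i<j}c_i\xi^i$ satisfies
\[
\xi D'=(\kappa+\xi\alpha(\xi))D-\frac{e_j}\epsilon\xi^j+O(\xi^{j+1})
\]
on an interval $(0,\xi_1]$. The number $\xi_1$, the bound on $\alpha$ and the bound on the remainder are independent of $\kappa$. Integration gives
\[
\xi^{-\kappa}D(\xi)\exp\Big(-\int_0^\xi\alpha\Big)=c_j\xi^{j-\kappa}+\Gamma+O(\xi^{j+1-\kappa})
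\]
with a constant $\Gamma$ and a remainder that is again uniform. It follows that $w_O-w_A=\Gamma\xi^\kappa+o(\xi^\kappa)$ as $\xi\to0_+$. Evaluation at $\xi_1$ gives $\Gamma=-c_j\xi_1^{j-\kappa}+O(1)$. Now $c_j=e_j/(\epsilon(\kappa-j))$, and $e_j$ has a positive limit as $\kappa\to j$. Therefore $\Gamma$ has the sign of $j-\kappa$ when $\kappa$ is close to $j$.

Thus $w_O<w_A$ for small $\xi>0$ if $\kappa$ is slightly larger than $n$, and $w_O>w_A$ if $\kappa$ is slightly smaller than $n+1$. On the compact interval between two such values of $\kappa$, both solutions are defined on a common interval $(0,\xi_2]$ and depend continuously on $\kappa$. Distinct solutions do not meet there. The intermediate value theorem applied to $(w_O-w_A)(\xi_2)$ proves the claim. We fix this $\kappa$. The solution $g_O$ then extends analytically through $z=1$.

\emph{Step 4: the region $z>1$.}
On the curve $g=-\sqrt z$ the right--hand side of \eqref{ODE} exceeds $(z-1)(\frac14+\frac1{2\sqrt z})>0$. It is also positive for $g=-2$. Hence $g>\max\{-2,-\sqrt z\}$, and the solution continues as long as it stays away from $g=1$, that is, from $w=-\epsilon$. In the variable $\zeta=z-1=-\xi$ the equation is
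\[
(\epsilon+w)\,\zeta w_\zeta=H(\zeta,w):=w(2g_0-w)+\frac\zeta{1+\zeta}G(g_0-w).
\]
Let $Q(\zeta)=\sum_{j\le n}c_j(-\zeta)^j$. Lemma \ref{Coef} provides $\zeta_1=O(1/n)$ such that
\begin{equation}\label{Barrier}
(\epsilon+Q)\,\zeta Q_\zeta<H(\zeta,Q)\quad\text{for }0<\zeta\le\zeta_1,\qquad Q(\zeta_1)\ge-\tfrac23c_1\zeta_1.
\end{equation}
By \eqref{Rec}, $c_{n+1}<0$. As $n$ is even, $w>Q$ for small $\zeta>0$. By \eqref{Barrier}, this inequality persists on $(0,\zeta_1]$ as long as $w>-\epsilon$.

Suppose that the solution ceases to exist at some $\bar\zeta\le\zeta_1$. The derivative of $(\epsilon+w)^2$ is $2H/\zeta$, which is bounded near $\bar\zeta$. Hence $w\to-\epsilon$ as $\zeta\to\bar\zeta$. Then $Q(\zeta_0)=-\epsilon$ for some $\zeta_0\le\bar\zeta$, and \eqref{Barrier} gives $H(\zeta_0,-\epsilon)>0$. The function $H(\cdot,-\epsilon)$ is increasing, so $H(\bar\zeta,-\epsilon)>0$. This means that $(\epsilon+w)^2$ increases near $\bar\zeta$, a contradiction. Thus $w$ exists up to $\zeta_1$, and $w(\zeta_1)>-\frac23c_1\zeta_1$.

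As $n\to\infty$ we have $g_0\to1$, $G_0\to\frac54$ and $c_1\to\frac58$. Consequently $H(\zeta_1,w)\ge(\frac54-\frac56+o(1))\zeta_1>0$ for $-\frac23c_1\zeta_1\le w\le0$. Clearly $H>0$ for $0\le w\le g_0$ as well. Since $\partial_\zeta H>0$ for $w<g_0$, the inequality $H>0$ persists along the solution while $w<g_0$. Once the solution has reached $w=g_0$, it cannot return below this value. Hence $w\ge\min\{w(\zeta_1),g_0\}>-\epsilon$ for all $\zeta\ge\zeta_1$. The solution is global and $\sup g<1$. Finally,
\[
z(1-g)g'=\tfrac14(g+2\gamma)(g-2-2\gamma)+O(1/z)
\]
as $z\to\infty$, which forces $g\to-2\gamma$. This proves \eqref{Goal}.
\end{proof}

\section{Singular solution}\label{Sing}
This section contains the proof of Theorem \ref{Main}. Fix a profile from Theorem \ref{Profile} with $\frac12<\gamma<\gamma_*<\frac23$. Then $2b<1$. Put
\[
\tau=T-t,\qquad s=-\log\tau,\qquad y=x/\tau^b,\qquad A=\Sigma^2,\qquad k=\sqrt{b/K}.
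\]
The function $\widehat Z=k\tau^{-b\gamma}W(y)$ solves $\partial_t\widehat Z+K\widehat\sigma^2\J\widehat Z=0$, where $\widehat\sigma$ is its first component. Define $\lambda>0$ by $\sup|\nabla A|=1-2\lambda$. Since $2\gamma>1$, the function $|y|A+|y|^2|\nabla A|$ is bounded. We may therefore fix $R\ge1$ with
\begin{equation}\label{Rchoice}
|y|A+(R^2+|y|^2)|\nabla A|\le(1-\lambda)R^2\quad\text{in }\R^3.
\end{equation}

The proof has three parts. We first split the linearized flow on a ball $B_1=B(0,R_1)$ into a decaying part and a finite dimensional part. We then prove a global estimate of order $M=m+3$, in which the viscous term has a good sign. Finally we select the data by a topological argument. The parameters are chosen in the order $m$, $R_1$, $T$. Constants $C$ never depend on $T$. Constants denoted by $C_0$ depend only on the profile and on $R$.

\subsection{Acoustic system}
The norm $|\nabla^jF|^2$ is the sum over all ordered $j$--tuples of indices.

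\begin{Lemma}\label{Comm}
Let $\alpha$ and $\phi\ge0$ be scalar functions and let $j\ge0$. Then
\begin{multline*}
-\int_\Omega\phi\,\nabla^jF:\nabla^j(\alpha\J F)\le\int_\Omega\Big(\frac12|\nabla(\phi\alpha)|+j\phi|\nabla\alpha|\Big)|\nabla^jF|^2\\
+C_j\int_\Omega|\nabla^jF|\Big(|\nabla(\phi\nabla\alpha)||\nabla^{j-1}F|+\phi\sum_{i=2}^j|\nabla^i\alpha||\nabla^{j+1-i}F|\Big),
\end{multline*}
where the second line is absent for $j=0$. On a ball $B_1$, with $\phi=1$, the same inequality holds after adding
\[
\int_{\partial B_1}\tfrac12|\alpha||\nabla^jF|^2+C_j|\nabla\alpha||\nabla^{j-1}F||\nabla^jF|
\]
to the right--hand side.
\end{Lemma}
\begin{proof}
We use the Leibniz rule. The term with no derivative on $\alpha$ is integrated by parts, using $F\cdot\J F=\dvr(F_0\mathbf F)$ and $|F_0\mathbf F|\le\frac12|F|^2$. The terms with one derivative on $\alpha$ add up to $j$ times the sum of
\[
\phi\,\partial_i\alpha\,\big(\partial_if_0\,\partial_lf_l+\partial_if_l\,\partial_lf_0\big)
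\]
over all derivatives $f=(f_0,f_1,f_2,f_3)$ of $F$ of order $j-1$. Here $i$ and $l$ are summed from $1$ to $3$. We have
\[
\partial_if_0\,\partial_lf_l=\partial_if_l\,\partial_lf_0+\partial_l(f_l\partial_if_0)-\partial_i(f_l\partial_lf_0).
\]
The last two terms are integrated by parts. What remains is bounded by $2\phi|\nabla\alpha||\nabla\mathbf f||\nabla f_0|\le\phi|\nabla\alpha||\nabla f|^2$. All other terms appear in the second line of the statement.
\end{proof}

The linearization around $\widehat Z$, in self--similar variables, is
\begin{equation}\label{Lin}
\partial_sv+b\big[(\gamma+y\cdot\nabla)v+A\J v+2\Sigma v_0\J W\big]=\mathcal N.
\end{equation}

\begin{Lemma}\label{Split}
There is $m_0$ such that the following holds for $m\ge m_0$ and $R_1>\sup A$. Equation \eqref{Lin} with $\mathcal N=0$ defines a strongly continuous semigroup $\mathcal T(s)$ on $H^m(B_1)$, and Duhamel's formula holds. There are a projection $\Pi$ of finite rank commuting with $\mathcal T(s)$, a number $0<\delta\le\frac34(1-2b)$ and a Euclidean norm $|\cdot|$ on the range $X_u$ of $\Pi$ such that
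\[
\|\mathcal T(s)(I-\Pi)\|\le Ce^{-2\delta s},\qquad\frac d{ds}|\mathcal T(s)\nu|\ge-\frac\delta2|\mathcal T(s)\nu|\quad\text{for }\nu\in X_u.
\]
\end{Lemma}
\begin{proof}
Extend the data to $\R^3$, cut off the coefficients outside $B(0,2R_1)$, and solve the resulting symmetric hyperbolic system. In the $L^2(B_1)$ energy identity the boundary term is at most $-\frac b2(R_1-\sup A)\int_{\partial B_1}|v|^2$. Hence a solution in $B_1$ is determined by the data and the right--hand side in $B_1$. This gives the semigroup, Duhamel's formula and the bound $\|\mathcal T(s)v\|_{L^2}\le e^{Cs}\|v\|_{L^2}$.

For smooth solutions, apply $\nabla^m$ to \eqref{Lin}. The commutator with $y\cdot\nabla$ contributes $-m\|\nabla^mv\|_{L^2}^2$. By Lemma \ref{Comm},
\begin{align*}
\frac1{2b}\frac d{ds}\|\nabla^mv\|_{L^2}^2\le{}&(C_0-2\lambda m)\|\nabla^mv\|_{L^2}^2+C\|v\|_{H^{m-1}}\|v\|_{H^m}\\
&+\int_{\partial B_1}C|\nabla^{m-1}v||\nabla^mv|-\tfrac12(R_1-\sup A)|\nabla^mv|^2.
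\end{align*}
Choose $m_0$ with $2\lambda m_0\ge C_0+2$ and use the norm $\|v\|_m^2=\|\nabla^mv\|_{L^2}^2+\|v\|_{L^2}^2$. The Young, trace and interpolation inequalities yield
\[
\frac d{ds}\|v\|_m^2\le-c\|v\|_m^2+C\|v\|_{L^2}^2.
\]
Thus $\|\mathcal T(s_*)v\|_m\le\frac12\|v\|_m+C\|v\|_{L^2}$ for some large $s_*$. Since $H^m(B_1)$ is compactly embedded in $L^2(B_1)$, there is an orthogonal projection $\Pi_0$ of finite rank with $\|\mathcal T(s_*)(I-\Pi_0)\|\le\frac34$. Lemma \ref{Quasi} now gives $\Pi$ and $\delta$. The norm on $X_u$ is obtained by rescaling a real Jordan basis.
\end{proof}

\subsection{Reference flow}
Let $Z^*$ correspond to $(\rho^*,u^*)$. Take $\chi\in C_c^\infty(B(0,2r_0))$ with $0\le\chi\le1$ and $\chi=1$ on $B(0,r_0)$. Put
\[
\overline Z=(\bar\sigma,\bar u)=\chi\widehat Z+(1-\chi)Z^*,\qquad V=(V_0,\mathbf V)=Z-\overline Z,\qquad v(s,y)=\tau^{b\gamma}V(t,\tau^by).
\]
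By \eqref{Sym},
\begin{equation}\label{Veq}
\partial_tV+u\cdot\nabla V+a(\sigma)\J V+K(\sigma^2-\bar\sigma^2)\J\overline Z-\big(0,\rho^{-1}\dvr\mathbb S(\nabla\mathbf V)\big)=f,
\end{equation}
where
\[
f=-\big(\partial_t\overline Z+K\bar\sigma^2\J\overline Z\big)-a_1(\sigma)\J\overline Z-u\cdot\nabla\overline Z+\big(0,\rho^{-1}\dvr\mathbb S(\nabla\bar u)\big).
\]
The first bracket vanishes in $B(0,r_0)$. Outside this ball it is bounded together with all its space derivatives, uniformly in $\tau$. The function $f$ is supported in a fixed bounded set.

Let $d\in C^\infty(\Omega)$ equal $|x|^2$ in $B(0,r_0)$, satisfy $d\ge r_0^2$ elsewhere, and be constant outside $B(0,2r_0)$. Define
\[
\ell=(R^2\tau^{2b}+d)^{1/2},\qquad\omega=\frac{\tau^b}\ell\le1,\qquad\phi_j=\ell^{2j+2\gamma-3}(1+\omega).
\]
Then $\ell\approx\ell_0$, and $\omega=(R^2+|y|^2)^{-1/2}$ in $B(0,r_0)$. By \eqref{ProfEst}, $\bar\sigma\ge c\ell^{-\gamma}$ and $|\nabla^i\overline Z|\le C\ell^{-\gamma-i}$. Since $1+2\gamma=1/b>2$ and $\frac32\gamma<1$,
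\begin{equation}\label{Scales}
\ell^{-1-2\gamma}\le\frac{\omega^2}\tau,\qquad\ell^{-1-\gamma}+\ell^{-1-\frac32\gamma}\le C\ell^{-2}\le C\tau^{-2b}.
\end{equation}
We set
\[
h_j=\phi_j|\nabla^jV|^2,\qquad h=\sum_{j\le M}h_j,\qquad\E=\int_\Omega h,\qquad\mathcal D=\frac1\tau\int_\Omega\omega h.
\]
On the set $|y|\le R_1$ the integral of $h_j$ is comparable to $\|\nabla^jv\|_{L^2(B_1)}^2$.

The Sobolev inequality on balls of radius $c\ell(t,x)$ gives
\begin{equation}\label{Sob}
|\nabla^iV|\le C\E^{1/2}\ell^{-\gamma-i}\qquad\text{for }i\le M-2.
\end{equation}
Hence $\frac12\bar\sigma\le\sigma\le2\bar\sigma$ when $\E$ is small. In that case, for $M\ge5$, Lemma \ref{Sound} and the chain rule give
\begin{equation}\label{Comp}
\ell^{\frac32\gamma}|\nabla^ia_1(\sigma)|+\ell^\gamma|\nabla^iu|+|\nabla^i\rho^{-1}|\le C\ell^{-i}\big(1+(\ell^3h)^{1/2}\big)\qquad\text{for }i\le M.
\end{equation}
The term $(\ell^3h)^{1/2}$ may be omitted when $i\le M-2$.

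\subsection{Uniform estimates}
\begin{Lemma}\label{Energy}
One can choose $m\ge\max\{m_0,2\}$, $R_1>\max\{1,\sup A\}$ and $\E_*\in(0,1)$ so that the following holds with $M=m+3$ for all small $T$. As long as $\E\le\E_*$, a classical solution satisfies
\begin{equation}\label{EnIneq}
\frac{d\E}{dt}\le\frac C\tau\|v\|_{L^2(B_1)}^2+C\tau^{-2b},
\end{equation}
and $v$ solves \eqref{Lin} in $B_1$ with
\begin{equation}\label{Nest}
\|\mathcal N\|_{H^m(B_1)}\le C\|v\|_{H^m(B_1)}^{4/3}+C\tau^{1-2b}.
\end{equation}
\end{Lemma}
\begin{proof}
Apply $\nabla^j$ to \eqref{Veq}, multiply by $\phi_j\nabla^jV$, integrate, and sum over $j\le M$. We obtain $\frac12\E'=I_1+\dots+I_6$. Here $I_1$ contains $\partial_t\phi_j$. The terms $I_2,\dots,I_5$ come, in this order, from
\begin{gather*}
K\bar\sigma^2\J V+2K\bar\sigma V_0\J\overline Z,\qquad K(\sigma^2-\bar\sigma^2)\J V+KV_0^2\J\overline Z,\\
u\cdot\nabla V+a_1(\sigma)\J V,\qquad\rho^{-1}\dvr\mathbb S(\nabla\mathbf V),
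\end{gather*}
and $I_6$ comes from $f$. Put $N_j=j+\gamma-\frac32$ and $h'=\sum_{j<M}h_j$.

From $\partial_t\log\ell=-bR^2\omega^2/\tau$ and $\partial_t\omega=-b\omega(1-R^2\omega^2)/\tau$ we get
\[
I_1\le\frac b\tau\sum_j\int_\Omega\Big(-N_jR^2\omega^2-\frac\omega4+C_0\omega^2\Big)h_j.
\]

For $I_2$ we use Lemma \ref{Comm} with $\alpha=K\bar\sigma^2$. The region $|x|\ge r_0$ contributes at most $C\E$. In $B(0,r_0)$ we have
\[
\alpha=b\tau^{b-1}A(y),\qquad|\nabla\log\ell|=\tau^{-b}|y|\omega^2,\qquad\tfrac12|\nabla\log\phi_M|\le(N_M+\tfrac12)|\nabla\log\ell|.
\]
Therefore, in this ball, the coefficient of $b\tau^{-1}\omega^2h_M$ in $I_1+I_2$ is at most
\[
-N_MR^2+(N_M+\tfrac12)|y|A+(M+\tfrac12)(R^2+|y|^2)|\nabla A|+C_0\le-\lambda MR^2+C_0.
\]
Here we used \eqref{Rchoice} and enlarged $C_0$. By \eqref{Scales}, all remaining terms of $I_2$ in the ball are bounded by $C\tau^{-1}\omega^2(h'+(h'h_M)^{1/2})$. Fix $m$ so large that $\lambda MR^2\ge C_0+1$ and $N_MR^2\ge C_0$. Young's inequality gives
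\[
I_1+I_2\le\frac b\tau\int_\Omega\Big(-\frac\omega4h+C_1\omega^2h'\Big)+C\E.
\]
Now fix $R_1\ge8C_1$. For small $T$ we have $C_1\omega\le\frac18$ outside the set $|y|\le R_1$. On that set we use the inequality
\[
\|v\|_{H^{M-1}(B_1)}^2\le\theta\|\nabla^Mv\|_{L^2(B_1)}^2+C_\theta\|v\|_{L^2(B_1)}^2
\]
with small $\theta$. We conclude that
\begin{equation}\label{I12}
I_1+I_2\le-c\,\mathcal D+\frac C\tau\|v\|_{L^2(B_1)}^2+C\E.
\end{equation}

In every product occurring in $\nabla^j$ of the remaining terms, at most one factor contains a derivative of $V$ of order greater than $M-2$. This is true because $M\ge5$. All other factors are estimated pointwise by \eqref{Sob} and \eqref{Comp}.

The coefficient $\alpha=KV_0(2\bar\sigma+V_0)$ satisfies $|\nabla^i\alpha|\le C\E^{1/2}\ell^{-2\gamma-i}$ for $i\le M-2$, and $|\nabla^i\alpha|\le C\ell^{-2\gamma-i}(\ell^3h)^{1/2}$ for $i\le M$. Lemma \ref{Comm} and \eqref{Scales} yield
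\[
I_3\le C\E^{1/2}\int_\Omega\ell^{-1-2\gamma}h\le C\E^{1/2}\mathcal D.
\]
For $I_4$ we use Lemma \ref{Comm} with $\alpha=a_1(\sigma)$, and we integrate the top order convective term by parts. This gives
\[
I_4\le C\int_\Omega\big(\ell^{-1-\gamma}+\ell^{-1-\frac32\gamma}\big)h\le C\tau^{-2b}\E.
\]
Since $\dvr\mathbb S(\nabla\mathbf V)=\mu\Delta\mathbf V+(\frac\mu3+\eta)\nabla\dvr\mathbf V$ and $\rho^{-1}\ge1$, one integration by parts gives
\[
I_5\le\sum_j\int_\Omega\Big(-\mu\phi_j|\nabla^{j+1}\mathbf V|^2+C\ell^{-1}h_j^{1/2}\phi_j^{1/2}|\nabla^{j+1}\mathbf V|+C\ell^{-2}h\Big)\le C\tau^{-2b}\E.
\]
Finally, $|\nabla^jf|\le C\ell^{-2-\gamma-j}(1+(\ell^3h)^{1/2})$ for $j\le M$. Hence
\[
\int_\Omega\phi_j|\nabla^jf|^2\le C\int_{\operatorname{supp}f}\ell^{-7}+C\int_\Omega\ell^{-4}h\le C\tau^{-4b},
\]
and $I_6\le C\tau^{-2b}$. For small $\E_*$ the term $I_3$ is absorbed by \eqref{I12}. This proves \eqref{EnIneq}.

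Rescaling \eqref{Veq} on the set $|y|\le R_1$ gives \eqref{Lin} with
\[
\mathcal N=-K(2k\Sigma v_0+v_0^2)\J v-Kkv_0^2\J W+\mathcal N_1.
\]
Here $\mathcal N_1$ collects the terms that gave rise to $I_4$, $I_5$ and $I_6$. They contain at most two derivatives of $v$, and $\|v\|_{H^{m+3}(B_1)}\le C$. By \eqref{Scales} and \eqref{Comp}, $\|\mathcal N_1\|_{H^m(B_1)}\le C\tau^{1-2b}$. The other terms are bounded by
\[
C\|v\|_{H^{m+1}(B_1)}^2\le C\|v\|_{H^m(B_1)}^{4/3}\|v\|_{H^{m+3}(B_1)}^{2/3}.
\]
This proves \eqref{Nest}.
\end{proof}

\subsection{Convergence}
Restrictions of functions from $C_c^\infty(\R^3)$ are dense in $H^m(B_1)$. Hence there is a linear map $\Psi:X_u\to C_c^\infty(\R^3;\R^4)$ with $\Pi\Psi\nu=\nu$ for all $\nu\in X_u$. Let $s_0=-\log T$. For $|\nu|\le e^{-7\delta s_0/6}$ we prescribe
\[
v(s_0,\cdot)=\Psi\nu.
\]
If $T$ is small, this defines admissible data that equal $(\rho^*,u^*)$ outside $B(0,2r_0)$, and $\E(0)\le CT^{7\delta/3}$. We follow the classical solution as long as
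\begin{equation}\label{Boot}
\E\le\E_*,\qquad\|v(s)\|_{H^m(B_1)}\le e^{-\delta s},\qquad|\Pi v(s)|\le e^{-7\delta s/6}.
\end{equation}
The first bound controls the $H^M$ norm of the solution and keeps $\rho$ in a compact subset of $(0,1)$ on every interval $[0,t_1]$ with $t_1<T$. By Lemma \ref{Local}, the solution cannot break down before the time $T$ while \eqref{Boot} holds.

Under \eqref{Boot}, integration of \eqref{EnIneq} gives $\E\le C(T^{2\delta}+T^{1-2b})$. Moreover, \eqref{Nest} and the choice of $\delta$ give $\|\mathcal N\|_{H^m(B_1)}\le Ce^{-4\delta s/3}$. By Duhamel's formula and Lemma \ref{Split},
\[
\|(I-\Pi)v(s)\|_{H^m(B_1)}\le Ce^{-2\delta(s-s_0)}e^{-7\delta s_0/6}+Ce^{-4\delta s/3}\le Ce^{-7\delta s/6}.
\]
For small $T$ the first two inequalities in \eqref{Boot} therefore hold with a factor $\frac12$ to spare. Only the third one can fail. At any time when it is an equality,
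\[
\frac d{ds}\Big(e^{7\delta s/6}|\Pi v|\Big)\ge\frac{7\delta}6-\frac\delta2-Ce^{-\delta s/6}>0.
\]

Suppose that for every $\nu$ the solution leaves \eqref{Boot} at a finite time $s(\nu)$. The last inequality and the continuous dependence on the data show that $s(\nu)$ is continuous. They also show that $s(\nu)=s_0$ when $|\nu|=e^{-7\delta s_0/6}$. Then
\[
\nu\mapsto e^{7\delta(s(\nu)-s_0)/6}\,\Pi v(s(\nu))
\]
is a continuous retraction of a closed ball in $X_u$ onto its boundary. This contradicts Brouwer's theorem. (If $X_u=\{0\}$, there is nothing to select.) Hence for some $\nu$ the solution exists on $[0,T)$ and satisfies \eqref{Boot} throughout.

For this solution $\sigma\approx\ell^{-\gamma}$, so \eqref{Rates} follows from \eqref{Sob} and Lemma \ref{Sound}. The bound $\E\le\E_*$ controls the Sobolev norm outside $B(0,r_0)$. Since $v(s)\to0$ uniformly in $B_1$, we obtain \eqref{Limit} with $k_1=Kk$ and $k_2=k$. Finally, for small $T$ the data satisfy $|Z(0,x)|\le C_*|x|^{-\gamma}$ in $B(0,2r_0)$, with $C_*$ independent of $r_0$. As $|P(\rho)|\le C(1+\sigma)^2$, integration over this ball gives \eqref{SmallEn}. Theorem \ref{Main} is proved.\qed

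\section{Appendix}
The first lemma supplies the information on the recurrence \eqref{Rec} used in the proof of Theorem \ref{Profile}.

\begin{Lemma}\label{Coef}
Let $\kappa$ be sufficiently large. Then $e_j>0$ for all $j<\kappa+1$. If, in addition, $n<\kappa<n+1$ with $n$ even, then \eqref{Barrier} holds with the number $\zeta_1>0$ defined by $c_n\zeta_1^n=\frac12c_1\zeta_1$, and $\zeta_1=O(1/n)$.
\end{Lemma}
\begin{proof}
All constants in this proof are independent of $\kappa$.

\emph{Step 1: positivity.}
As $\kappa\to\infty$ we have $\epsilon(\kappa-j)\to2$ for fixed $j$, while $G_0\to\frac54$ and $G_1\to2$. With $\theta=\frac58$, the recurrence gives
\begin{equation}\label{First}
(c_1,\dots,c_5)\to\Big(\theta,\ \theta^2,\ \frac32\theta^3,\ \frac{16}5\theta^4,\ \frac{37}4\theta^5\Big).
\end{equation}
All five limits exceed $\frac13$. Let $6\le j<\kappa+1$ and suppose that $c_i>\frac13$ for $i<j$. With $S=\sum_{i=2}^{j-2}c_i$ we have
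\[
\Big(1+\frac j2\Big)q_j\ge(j+2)c_1c_{j-1}+\frac43S,\qquad\sum_{i<j}q_i\ge c_1^2+2c_1S.
\]
Therefore
\[
e_j-(j-2)c_1c_{j-1}\ge(4c_1-G_1)c_{j-1}+\Big(\frac43+\frac32c_1-G_1\Big)S+\Big(G_0-G_1c_1+\frac34c_1^2\Big).
\]
The three brackets tend to $\frac12$, $\frac{13}{48}$ and $\frac{75}{256}$. Hence
\begin{equation}\label{Lower}
e_j\ge(j-2)c_1c_{j-1}.
\end{equation}
If $j<\kappa$, then $0<\epsilon(\kappa-j)<2$, and so $c_j\ge2c_1c_{j-1}\ge\frac65c_{j-1}$. This closes the induction and proves the first assertion. By \eqref{First}, inequality \eqref{Lower} also holds for $j=3,4,5$, and $e_2\ge c_1^2$.

From now on let $n<\kappa<n+1$. The geometric growth just proved gives $\sum_{i<l}c_i\le Cc_l$ for $l\le n$. Consequently
\begin{equation}\label{Tail}
G_0+\sum_{i<j}(c_i+q_i)\le Cq_j\qquad\text{for }2\le j\le n+1.
\end{equation}

\emph{Step 2: growth.}
For $1\le j\le n$ put
\[
\pi_j=c_1\prod_{l=2}^j\frac{c_1}{\epsilon(\kappa-l)},\qquad d_j=\frac{c_j}{\pi_j}.
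\]
Then $d_1=1$ and $d_j=e_j/(c_1\pi_{j-1})$ for $j\ge2$. The factors in $\pi_j$ increase with $l$, so $\pi_i\pi_l\le c_1\pi_{i+l-1}$. By \eqref{Lower} and \eqref{Tail}, there is a constant $L$ such that, for $2\le j\le n$,
\begin{equation}\label{dj}
(j-2)d_{j-1}\le d_j\le\Big(\frac j2+L\Big)\sum_{i=1}^{j-1}d_id_{j-i},\qquad d_2\ge1.
\end{equation}
Let $\Lambda=4(1+L)$ and $\beta_j=N(N+1)\cdots(N+j-1)$, where $N\ge2$ is an integer. We claim that
\[
d_j\le\frac{\Lambda\beta_j}{N^2j^2}\qquad\text{for }2\le j\le n
\]
if $N$ is large. This holds for $j=2$. For $2\le i\le j-2$ we have $\beta_i\beta_{j-i}\le\beta_2\beta_{j-2}\le2N^2\beta_{j-2}$, and $\sum_{i=2}^{j-2}i^{-2}(j-i)^{-2}\le6j^{-2}$. The induction hypothesis thus gives, for $j\ge3$,
\[
d_j\le\frac{\Lambda\beta_{j-1}}{N^2j^2}\Big[\frac{(j+2L)j^2}{(j-1)^2}+\frac{(6j+12L)\Lambda}{N+j-2}\Big].
\]
The bracket is at most $j+C$, with $C$ independent of $N$. The claim follows when $N\ge C+1$. We fix such an $N$ and obtain
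\begin{equation}\label{Gevrey}
d_j\le C(j-1)!\,j^N,\qquad d_n\ge(n-2)!.
\end{equation}

\emph{Step 3: the intermediate terms are small.}
For $\zeta>0$ let $T_j=c_j\zeta^j$ and $X=c_1\zeta/\epsilon$. Then
\[
\frac{T_j}{T_1}=\frac{d_jX^{j-1}}{\prod_{l=2}^j(\kappa-l)}.
\]
Take $\zeta=\zeta_1$, so that $T_n=\frac12T_1$. Since $\prod_{l=2}^n(\kappa-l)\le(n-1)!$, we get $X^{n-1}\le n$ from \eqref{Gevrey}. In particular $X\le2$ and $\zeta_1=O(1/n)$. For $2\le j\le n-1$, \eqref{Gevrey} also gives
\begin{equation}\label{Tj}
\frac{T_j}{T_1}\le Cj^NX^{j-1}\binom{n-2}{j-1}^{-1}.
\end{equation}
Put $J=N+4$. The right--hand side is $O(1/n)$ for $j<J$, and it is $O(n^{-2})$ for $J\le j\le n-J$. For $n-J<j<n$ we distinguish two cases. If $X\le\frac12$, the right--hand side of \eqref{Tj} is exponentially small in $n$. If $X>\frac12$, then \eqref{dj} gives $T_{j+1}/T_j\ge(j-1)/(2J)$, so that $T_j\le CT_n/n$. Altogether,
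\begin{equation}\label{Mid}
\sum_{j=2}^{n-1}T_j\le\frac CnT_1,\qquad\sum_{\substack{2\le i,l\le n-1\\i+l>n}}T_iT_l\le\frac C{n^2}T_1T_n.
\end{equation}
The second inequality follows from the first because $T_1=2T_n$. In both inequalities the quotient of the two sides is nondecreasing in $\zeta$. Hence \eqref{Mid} holds for all $0<\zeta\le\zeta_1$. As $n$ is even, we get $Q(\zeta_1)=(-\frac12+O(1/n))c_1\zeta_1$, which is the second part of \eqref{Barrier}.

\emph{Step 4: the sign of the residual.}
Let $E=(\epsilon+Q)\zeta Q_\zeta-H(\zeta,Q)$ and $\xi=-\zeta$. By \eqref{Rec}, the Taylor coefficients of $E$ vanish up to the order $n$. Writing $G(g_0-Q)=\sum_{j=0}^{2n}G^{[j]}\xi^j$, we therefore have
\[
E=\sum_{\substack{i,l\le n\\i+l>n}}\Big(1+\frac{i+l}2\Big)c_ic_l\xi^{i+l}+\frac{\xi^{n+1}}{1-\xi}\sum_{j\le n}G^{[j]}+\frac\xi{1-\xi}\sum_{j>n}G^{[j]}\xi^j.
\]
Let $0<\zeta\le\zeta_1$. By \eqref{Tail} with $j=n+1$, the last two terms are bounded by $C\sum_{i+l>n}T_iT_l$. By \eqref{Mid}, this is at most $CT_1T_n$. In the first sum, the pairs $(1,n)$ and $(n,1)$ contribute $-(n+3)T_1T_n$, because $n$ is even. The pair $(n,n)$ contributes $(n+1)T_n^2\le\frac12(n+1)T_1T_n$. All other pairs contribute at most $CT_1T_n$ in total, again by \eqref{Mid}. Thus $E\le(C-\frac n2)T_1T_n<0$ for large $n$.
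\end{proof}

The remaining three lemmas are classical. The first is the theorem of Briot and Bouquet \cite[Section 11.1]{Hille}. Its proof by majorants gives the dependence on parameters.

\begin{Lemma}\label{BB}
Let $\mathcal F(\xi,w)$ be analytic near $(0,0)$, with $\mathcal F(0,0)=0$. Assume that $\partial_w\mathcal F(0,0)$ is not a positive integer. Then $\xi w'=\mathcal F(\xi,w)$ has a unique analytic solution with $w(0)=0$. If $\mathcal F$ depends analytically on a parameter, the solution is defined on a locally uniform neighborhood of $0$ and depends continuously on the parameter.
\end{Lemma}

The next statement is the structure theorem for quasi--compact semigroups \cite[Section V.3]{EN}.

\begin{Lemma}\label{Quasi}
Let $\mathcal T(s)$ be a strongly continuous semigroup on a Banach space. Assume that $\|\mathcal T(s_*)-\mathcal K\|<1$ for some $s_*>0$ and some compact operator $\mathcal K$. Then there is a projection $\Pi$ of finite rank, commuting with $\mathcal T(s)$, such that $\|\mathcal T(s)(I-\Pi)\|$ decays exponentially and all eigenvalues of the generator on the range of $\Pi$ have nonnegative real part.
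\end{Lemma}

Finally, we use the local theory of symmetric hyperbolic--parabolic systems \cite{Kaw}.

\begin{Lemma}\label{Local}
For admissible data, problem \eqref{NS} has a unique maximal classical solution. It can be continued as long as $(\rho-\varrho,u)$ stays bounded in $H^5(\Omega)$ and $\rho$ stays in a compact subset of $(0,1)$. On compact subintervals of its interval of existence, it depends continuously on the data in the topology of $\bigcap_jH^j(\Omega)$.
\end{Lemma}

\end{document}
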